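# Existence and regularity of cracks in planar finite elasticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that minimizers of frame-indifferent Griffith energies in the plane have closed cracks, which are $C^{1,\alpha}$ curves outside a closed set of zero length. At large strains the stored energy is asymptotically 2-homogeneous and strongly quasiconvex. No convexity, isotropy or bound on the ellipticity ratio is assumed. For quasiconvex energies this gives the existence of strong solutions. For single-well energies the cracks are Ahlfors regular uniformly in the small strain parameter, so that they converge as closed sets in the small strain limit. The main new ingredient is an estimate in nonlinear elasticity: frame indifference forces the gradients of planar elastic minimizers into $L^q$ for some $q>4$.

## 1 Introduction

The direct method solves free discontinuity problems among functions whose jump set is merely rectifiable. Such a set may be dense, and it is a separate problem to decide whether the jump set of a minimizer is closed and made of regular pieces. In the plane, a cut of length $r$ costs $r$ and releases roughly the bulk energy in a disc of radius $r$. To exclude clouds of small cuts, one needs the energy of uncut minimizers to decay faster than $r$. For energies of quadratic growth, this corresponds to a gradient in $L^q$ with $q>4$. We show that frame indifference, usually the source of the difficulties in nonlinear elasticity, provides this estimate.

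The motivation is the formulation of Griffith's theory by Francfort and Marigo [22], in which one minimizes elastic energy plus crack length. For quasiconvex stored energies there is a general existence theory in spaces of functions with jumps [4, 15, 24]. It does not say whether the minimizers solve the original, strong problem, where the crack is a closed set.

The passage from weak to strong solutions was found by De Giorgi, Carriero and Leaci [19] for the Mumford–Shah functional; see [10, 28] for other bulk terms with a convex principal part. Partial regularity of the jump set is due to David and to Ambrosio, Fusco and Pallara (see [5, 16]). In linearized elasticity, strong solutions were obtained in [14, 12], partial regularity in the plane in [6, 25], and uniform rectifiability in [32]. All these results rest on elliptic estimates for a convex bulk energy.

Finite elasticity does not offer such estimates. Gehring's lemma gives minimizers of quasiconvex integrals only an unspecified amount of extra integrability. Their singular set was recently shown to have less than full dimension [18], which does not suffice to control a one-dimensional crack. The closest result known to us is due to Acerbi, Fonseca and Fusco [1]. They obtain strong solutions in the plane for the densities $\frac12|F|^2+h(\det F)$, with $h$ convex and of linear growth.

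A related question arises at small strains. Friedrich and Schmidt [26] extended the geometric rigidity estimate of Friesecke, James and Müller [27] to cracked planar bodies, and Friedrich [23] used this to derive linearized Griffith energies by $\Gamma$-convergence. A central obstacle in [26] is the accumulation of microcracks on many scales. Convergence of energies does not tell whether such patterns occur in minimizers.

We answer both questions for general frame-indifferent energies that are asymptotically 2-homogeneous and strongly quasiconvex. Cracks of minimizers are closed and almost everywhere of class $C^{1,\alpha}$. For single-well energies they satisfy density bounds that do not deteriorate in the small strain limit.

The method is planar and uses the quadratic growth. It does not cover energies that blow up as $\det F\to0$, and we study the crack only in the interior of the body.

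Section 2 states the results and outlines the proof, and Section 3 collects tools. The elastic estimate is proved in Section 4 and a rigidity estimate for small cracks in Section 5. Section 6 contains the density bounds and the existence theorem. Partial regularity is proved in Section 7.

## 2 The main results and overview of the proof

### 2.1 The setting

Let $\Omega\subset\mathbb R^2$ be open and bounded. We write $GSBV^2(\Omega)$ for the maps $y:\Omega\to\mathbb R^2$ with components in $GSBV(\Omega)$, approximate gradient $\nabla y\in L^2$, and jump set satisfying $\mathcal H^1(J_y)<\infty$ (see [5, 15]). Fix $0<\lambda\le\Lambda$. The stored energy $W:\mathbb R^{2\times2}\to[0,\infty)$ satisfies:

**(W1)** $W$ is continuous, $\min W=0$, and $W(RF)=W(F)$ for all $R\in SO(2)$.

**(W2)** The limit $V(F)=\lim_{t\to\infty}t^{-2}W(tF)$ exists locally uniformly, $\lambda|F|^2\le V(F)\le\Lambda|F|^2$, and $V-\lambda|\cdot|^2$ is quasiconvex.

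In particular, for every $\eta>0$,
$$|W(F)-V(F)|\le\eta|F|^2+C_\eta .\tag{2.1}$$
For the small strain limit we add the usual single-well condition:

**(W3)** $\lambda\operatorname{dist}^2(F,SO(2))\le W(F)\le\Lambda\operatorname{dist}^2(F,SO(2))$, and $W(\mathrm{Id}+G)=Q(G)+o(|G|^2)$ for a quadratic form $Q$.

For $\varepsilon>0$ consider the Griffith energy
$$E_\varepsilon(y,U)=\frac1\varepsilon\int_UW(\nabla y)\,dx+\mathcal H^1(J_y\cap U).$$
This is the functional of [26], without the constraint on $\|\nabla y\|_\infty$ imposed there. We call $y\in GSBV^2(\Omega)$ a *minimizer* if $E_\varepsilon(y,\Omega)\le E_\varepsilon(z,\Omega)$ for all $z\in GSBV^2(\Omega)$ with $\{z\ne y\}\Subset\Omega$. Its *crack* $K$ is the support in $\Omega$ of the measure $\mathcal H^1|_{J_y}$.

### 2.2 Regularity of cracks

**Theorem 2.1.** *Assume (W1) and (W2). There are $q_1>4$ and $\alpha>0$, depending only on $\lambda,\Lambda$, and $c=c(W)>0$, such that every minimizer $y$ of $E_\varepsilon$ has the following properties.*

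*(i) $\mathcal H^1(K\setminus J_y)=0$ and $y\in W^{1,q_1}_{\rm loc}(\Omega\setminus K)$.*

*(ii) For $x\in K$ and $r\le\varepsilon$ with $B_r(x)\subset\Omega$,*
$$cr\le\mathcal H^1(K\cap B_r(x))\le2\pi r.\tag{2.2}$$

*(iii) Outside a relatively closed set of $\mathcal H^1$-measure zero, $K$ is locally a $C^{1,\alpha}$ curve.*

**Corollary 2.2.** *Let $W$ be quasiconvex and satisfy (W1) and (W2). Let $\Omega\subset\Omega'$ be bounded Lipschitz domains and $g\in W^{1,2}(\Omega';\mathbb R^2)$. Then*
$$\frac1\varepsilon\int_{\Omega\setminus K}W(\nabla y)\,dx+\mathcal H^1(K)+\mathcal H^1(\{x\in\partial\Omega\cap\Omega':y\ne g\})$$
*attains its minimum among relatively closed sets $K\subset\Omega$ and maps $y\in W^{1,2}_{\rm loc}(\Omega\setminus K;\mathbb R^2)$. There is a minimizing pair with the properties (i)–(iii).*

The last term is understood in the sense of traces.

**Theorem 2.3.** *Assume (W1)–(W3). Then (2.2) holds for all $x\in K$ and all discs $B_r(x)\subset\Omega$, with $c$ depending only on $W$.*

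*Consequently, let $y_k$ be minimizers of $E_{\varepsilon_k}$ with cracks $K_k$, where $\varepsilon_k\to0$. Along a subsequence, $\mathcal H^1|_{K_k}$ converges weakly\* in $\Omega$ to a measure $\mu$ with $cr\le\mu(B_r(x))\le2\pi r$ for $x\in\operatorname{spt}\mu$ and $B_r(x)\subset\Omega$. The sets $K_k$ converge to $\operatorname{spt}\mu$ locally in the Hausdorff sense. In particular, every compact subset of $\Omega\setminus\operatorname{spt}\mu$ is free of cracks for large $k$.*

### 2.3 An estimate in nonlinear elasticity

Let $\mathcal V$ be the set of continuous, frame-indifferent, positively 2-homogeneous functions $V$ such that $\lambda|F|^2\le V\le\Lambda|F|^2$ and $V-\lambda|\cdot|^2$ is quasiconvex. This set is convex. It contains $\lambda|\cdot|^2$ and the function $V$ of (W2).

Let $D$ be a disc or a half-disc. We denote by $\mathcal T(D)$ the maps in $W^{1,2}(D;\mathbb R^2)$ that vanish on the circular part of $\partial D$. A *$V$-minimizer in $D$* is a map $y\in W^{1,2}(D;\mathbb R^2)$ that minimizes $\int_DV(\nabla\,\cdot)$ in $y+\mathcal T(D)$. The flat side of a half-disc is thus traction free. We write $B_1^\pm=B_1\cap\{\pm x_2>0\}$, and $sD$ for the dilation of $D$ about its center.

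**Theorem 2.4.** *There are $q>4$ and $C$, depending only on $\lambda,\Lambda$, such that for $V\in\mathcal V$ and $D\in\{B_1,B_1^+\}$ every $V$-minimizer in $D$ satisfies*
$$\|\nabla y\|_{L^q(\frac12D)}\le C\|\nabla y\|_{L^2(D)}.$$
*Hence, with $\delta=1-4/q>0$,*
$$\int_{sD}|\nabla y|^2\le Cs^{1+\delta}\int_D|\nabla y|^2\qquad(0<s<1).\tag{2.3}$$

**Remark 2.5.** (i) The polyconvex function
$$W_0(F)=|F|^2-2\det F+\sqrt{1+(\det F-1)^2}-1$$
satisfies (W1)–(W3) for suitable $\lambda,\Lambda$. Let $U\ge0$ be any quasiconvex, frame-indifferent, positively 2-homogeneous function, for instance $(\sum_i|Fa_i|^4+\kappa(\det F)^2)^{1/2}$ with $a_i\in\mathbb R^2$ and $\kappa\ge0$. For $\eta>0$ and $m>U(\mathrm{Id})$, the energy $\eta W_0+\max\{U-m,0\}$ is quasiconvex and satisfies (W1)–(W3). So the anisotropy and the ellipticity ratio at large strains are unrestricted.

(ii) Mere quasiconvexity is not enough for Theorem 2.4. The function $V=\max\{|F|^2,\frac52\det F\}$ is polyconvex, coercive and frame indifferent. The map $y(x)=x|x|^{-1/2}$ satisfies $V(\nabla y)=\frac52\det\nabla y$, so it is a $V$-minimizer. It does not belong to $W^{1,4}$.

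### 2.4 Overview of the proof

Inner variations show that the Eshelby tensor $\Sigma=V(F)\mathrm{Id}-F^TDV(F)$ is divergence free, so that $\Sigma=\operatorname{cof}\nabla v$ for a planar map $v$. Homogeneity makes $\Sigma$ trace free. By frame indifference, $\Sigma$ is conjugate to a symmetric matrix. Together these facts give $|\Sigma|^2\le-C\det\Sigma$. Thus $v$ is quasiregular up to a reflection, and we expect $\Sigma\in L^{2+}$. Away from two planes of matrices, $|\Sigma|$ is comparable to $|F|^2$. On these planes the equilibrium equation reduces to the Cauchy–Riemann equations. This yields $\nabla y\in L^{4+}$.

For the Dirichlet energy, $\Sigma$ is the Hopf differential, whose use in regularity theory is well established; see [7, 30] and, for fracture, [1]. Quasiregular maps have been used for planar elliptic equations since Morrey [33]. We have not seen the observation that frame indifference produces one for anisotropic energies.

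This argument needs $\Sigma\in L^2$ from the start, whereas a priori $\Sigma$ is only integrable. We close the gap by a continuity method that joins $V$ to the Dirichlet integrand and treats all minimizers at once. A penalization deals with their nonuniqueness.

The density bounds follow the scheme of [19], in two regimes. On scales below $\varepsilon$ the relevant strains are large, and we use Theorem 2.4. On scales above $\varepsilon$ they are small, and a rigidity estimate reduces the problem to linear elasticity. For partial regularity we combine the half-disc case of Theorem 2.4 with a comparison between the crack and a chord.

## 3 Preliminaries

We write $\langle f\rangle_B$ for the mean of $f$ over $B$, and $|F|$ for the Frobenius norm. The divergence acts on rows. The map $\operatorname{cof}$, with $F^T\operatorname{cof}F=(\det F)\mathrm{Id}$, is a linear involution of $\mathbb R^{2\times2}$ that preserves norm and determinant. A property holds *on most of* a disc $B$ if it fails on a set of measure at most $|B|/100$. By $\mathcal H^1_\infty$ we denote the Hausdorff content.

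### 3.1 Slicing

Estimates of the following type are used for linearized strains in [11].

**Lemma 3.1.** *Let $B$ be a disc of radius at most $1$ and let $t>0$.*

*(i) If $y\in GSBV^2(B)$, the pairs $(a,b)\in B\times B$ with $|y(a)-y(b)|>t\int_B|\nabla y|$ have measure at most $C(\mathcal H^1(J_y)+1/t)$.*

*(ii) Let $f\in BV(B;\mathbb R^2)$, let $N$ be a Borel set, and let $\nu$ be a measure with $\nu(B\setminus N)\le d$. Suppose that $|Df\,\xi|\le\mathcal L^2+\nu$ on $B\setminus N$ for all unit vectors $\xi$. Then the pairs with $|f(a)-f(b)|>|a-b|+td$ have measure at most $C(\mathcal H^1_\infty(N)+1/t)$.*

*Proof.* Fix $\xi$ and slice by lines parallel to $\xi$ [5, Section 3.11]. In (ii), the lines meeting $N$ have measure at most $C\mathcal H^1_\infty(N)$. The positive part of $|Df\,\xi|-\mathcal L^2$ has mass at most $d$ on $B\setminus N$, and it is the integral of the corresponding positive parts on the lines. Discard a further set of lines of measure at most $1/t$. On the remaining lines, the variation of $f$ along any segment exceeds its length by at most $td$. Now write $b=a+s\xi$ and integrate over $\xi$. Part (i) is proved in the same way, because $y$ is absolutely continuous on almost every line that misses $J_y$. $\square$

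By (i), Fubini's theorem and scaling, there is a universal $\theta_0>0$ with the following property. If $\mathcal H^1(J_y\cap B_r(x))\le\theta_0r$, then there is $m_{x,r}\in\mathbb R^2$ with
$$|y-m_{x,r}|\le Cr\langle|\nabla y|\rangle_{B_r(x)}\quad\text{on most of }B_r(x).\tag{3.1}$$

### 3.2 Sobolev maps

We use three known results.

* A nonnegative quasiconvex integrand of at most quadratic growth defines a weakly lower semicontinuous integral on $W^{1,2}$ [2].
* If $u_k\rightharpoonup u$ in $W^{1,2}(B)$, then along a subsequence there are $\tilde u_k\rightharpoonup u$ with $|\nabla\tilde u_k|^2$ equi-integrable and $|\{\nabla\tilde u_k\ne\nabla u_k\}|\to0$ [21, Lemma 1.2].
* For $w\in W^{1,2}(B;\mathbb R^2)$ there is $R\in SO(2)$ with $\|\nabla w-R\|_{L^2(B)}\le C\|\operatorname{dist}(\nabla w,SO(2))\|_{L^2(B)}$ [27].

**Lemma 3.2.** *Let $D$ be a disc or half-disc, with circular boundary part $\Gamma$. If $z\in W^{1,2}(D)$ and $g_k\rightharpoonup z|_\Gamma$ in $W^{1,2}(\Gamma)$, then there are $z_k\to z$ in $W^{1,2}(D)$ with $z_k=g_k$ on $\Gamma$.*

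*Proof.* Add to $z$ the harmonic extension of $g=g_k-z|_\Gamma$, after an even reflection if $D$ is a half-disc. Its squared $W^{1,2}$-norm is at most $C\|g\|_{L^2(\Gamma)}\|g\|_{W^{1,2}(\Gamma)}\to0$. $\square$

### 3.3 Higher integrability

We use Gehring's lemma in the following form [29, Section 6.4]. Let $f\in L^2_{\rm loc}(B_1)$ and $g\in L^4(B_1)$ be nonnegative, and suppose $\langle f^2\rangle_B\le A\langle f\rangle_{2B}^2+A\langle g^2\rangle_{2B}$ whenever $2B\Subset B_1$. Then there are $p\in(2,4]$ and $C$, depending only on $A$, with
$$\|f\|_{L^p(B_{3/4})}\le C\big(\|f\|_{L^1(B_1)}+\|g\|_{L^4(B_1)}\big).\tag{3.2}$$

Let $L=\{tR:t\ge0,\ R\in SO(2)\}$ be the plane of conformal matrices. For $U'\Subset U$, $2\le q<\infty$ and $h\in W^{1,2}(U;\mathbb R^2)$, the Calderón–Zygmund estimate for $\bar\partial$ gives
$$\|\nabla h\|_{L^q(U')}\le C\big(\|\operatorname{dist}(\nabla h,L)\|_{L^q(U)}+\|\nabla h\|_{L^2(U)}\big).\tag{3.3}$$
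Here $C$ depends only on $q$, $\operatorname{diam}U$ and $\operatorname{dist}(U',\partial U)$.

The next lemma is a form of the approximation principle of Caffarelli and Peral [8]. The proof follows the stopping time argument of [3].

**Lemma 3.3.** *For $2<p<q$ and $N\ge1$ there is $\sigma>0$ with the following property. Let $0\le f\in L^2(B_1)$. Suppose that for every disc $B$ with $8B\subset B_1$ there is $h\ge0$ on $B$ with*
$$\langle h^q\rangle_B^{2/q}\le N\langle f^2\rangle_{8B},\qquad\langle(f-h)_+^2\rangle_B\le\sigma\langle f^2\rangle_{8B}.$$
*Then $f\in L^p(B_{1/2})$.*

*Proof.* Let $\frac12\le\rho<\rho'\le1$, $A\ge1$, and $t>t_0:=40(\rho'-\rho)^{-1}\|f\|_{L^2}$. Almost every $x\in B_\rho\cap\{f>t\}$ has a radius $r_x<(\rho'-\rho)/40$ such that $\langle f^2\rangle_{B_r(x)}$ equals $t^2$ for $r=r_x$ and is at most $t^2$ for $r_x\le r\le\rho'-\rho$. Choose a disjoint subfamily $B_i$ of these discs such that the $5B_i$ cover those points. Then $t^2|B_i|\le2\int_{B_i\cap\{f>t/2\}}f^2$.

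Apply the hypothesis on $5B_i$. On $\{f>At\}$ we have $f^2\le4(f-h)_+^2+4h^2\chi_{\{h>At/2\}}$. Summing over $i$ gives
$$\int_{B_\rho\cap\{f>At\}}f^2\le\kappa\int_{B_{\rho'}\cap\{f>t/2\}}f^2,\qquad\kappa=C(N,q)(\sigma+A^{2-q}).$$
Put $I(\rho)=\int_{B_\rho}f^2\min\{f,T\}^{p-2}$. Integration against $t^{p-3}dt$ yields
$$I(\rho)\le\kappa(2A)^{p-2}I(\rho')+(At_0)^{p-2}\|f\|^2_{L^2}.$$
Choose $A$ and then $\sigma$ so that $\kappa(2A)^{p-2}\le\frac12$. The usual iteration [29, Lemma 6.1] bounds $I(\frac12)$ independently of $T$. $\square$

## 4 An estimate for elastic minimizers

In this section $V\in\mathcal V$, and constants $C$ depend only on $\lambda,\Lambda$.

### 4.1 The Eshelby tensor

Being rank-one convex with quadratic growth, $V$ is locally Lipschitz. We do not assume more smoothness. Let $\partial V(F)$ be Clarke's subdifferential [13], the convex hull of all limits of $DV(F_j)$ with $F_j\to F$. Every $S\in\partial V(F)$ satisfies
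$$|S|\le C|F|,\qquad S:F=2V(F),\qquad SF^T=FS^T,\tag{4.1}$$
$$V(F+G)\ge V(F)+S:G+\lambda|G|^2\quad\text{if }\operatorname{rank}G\le1.\tag{4.2}$$
At points of differentiability these relations follow from growth, homogeneity, frame indifference and rank-one convexity, respectively. They persist under limits and convex combinations.

Let $A_\pm$ minimize $V$ on $\{\det=\pm1\}$, and set $\beta_\pm=V(A_\pm)$ and $L_\pm=\{FA_\pm:F\in L\}$. Then $2\lambda\le\beta_\pm\le2\Lambda$ and $|A_\pm|+|A_\pm^{-1}|\le C$.

**Lemma 4.1.** *Let $S\in\partial V(F)$ and $\Sigma=V(F)\mathrm{Id}-F^TS$. Then*
$$|\Sigma|^2\le-C\det\Sigma,\tag{4.3}$$
$$\operatorname{dist}^2(\beta_-F+\operatorname{cof}S,L_+)+\operatorname{dist}^2(\beta_+F-\operatorname{cof}S,L_-)\le C|\Sigma|.\tag{4.4}$$

*Proof.* Both inequalities are homogeneous in $F$. By (4.1), $\Sigma$ is trace free, $|\Sigma|\le C|F|^2$, and
$$\det\Sigma=-V(F)^2+\det F\det S.$$
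If $|\det F|\le c_0|F|^2$ with $c_0$ small, then $-\det\Sigma\ge\frac12\lambda^2|F|^4$, and both claims follow.

Otherwise we may normalize $\det F=\pm1$, so that $|F|+|F^{-1}|\le C$. The matrix
$$F^{-T}\Sigma F^T=V(F)\mathrm{Id}-SF^T$$
is symmetric and trace free. Its squared norm therefore equals $-2\det\Sigma$, which proves (4.3).

For $R\in SO(2)$ we have
$$\det(RA_\pm-F)=\pm2-R:\big((\operatorname{cof}F)A_\pm^T\big).$$
The matrix $(\operatorname{cof}F)A_\pm^T$ has determinant $1$, so the sum of its singular values is at least $2$. As $R$ varies, the last term thus takes every value in $[-2,2]$. We can therefore choose $R$ such that $G=RA_\pm-F$ has rank at most one. Since $\det(F+G)=\det F$, we get $\operatorname{cof}F:G=0$.

By the definition of $\Sigma$,
$$S=\pm V(F)\operatorname{cof}F-F^{-T}\Sigma .$$
Hence (4.2) gives
$$0\le V(F)-\beta_\pm\le C|\Sigma||G|-\lambda|G|^2.$$
It follows that $\operatorname{dist}(F,L_\pm)\le|G|\le C|\Sigma|$ and $|\operatorname{cof}S\mp\beta_\pm F|\le C|\Sigma|$. So one of the two matrices in (4.4) is $O(|\Sigma|)$, and the other is $(\beta_++\beta_-)F+O(|\Sigma|)$. Since $|\Sigma|\le C$, this proves (4.4). $\square$

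### 4.2 An a priori estimate

Let $\Psi(a)=\sqrt{1+|a|^2}-1$, so that $|\nabla\Psi|\le1$.

**Lemma 4.2.** *There is $q=q(\lambda,\Lambda)>4$ with the following property. Let $D\in\{B_1,B_1^+\}$, $\bar y\in W^{1,2}(D)$ and $\kappa\in\{0,1\}$. Let $y$ minimize $\int_DV(\nabla y)+\kappa\Psi(y-\bar y)$ in $y+\mathcal T(D)$. If $\nabla y\in L^4(sD)$ for all $s<1$, then*
$$\|\nabla y\|_{L^q(\frac12D)}\le C\big(\|\nabla y\|_{L^2(D)}+1\big).$$
*If $\kappa=0$, the constant $1$ can be omitted.*

*Proof.* The last assertion follows by applying the estimate to $ty$ and letting $t\to\infty$.

*Step 1: the equations.* Let $\varphi,\xi\in C_c^\infty(B_1;\mathbb R^2)$. If $D=B_1^+$, we require $\xi_2=0$ on $\{x_2=0\}$. For small $t$, the map $y_t=(y+t\varphi)\circ(\mathrm{id}+t\xi)^{-1}$ is a competitor, and
$$\int_DV(\nabla y_t)=\int_DV\big((\nabla y+t\nabla\varphi)(\mathrm{Id}+t\nabla\xi)^{-1}\big)\det(\mathrm{Id}+t\nabla\xi).$$
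Let $\mathcal S$ be the set of measurable selections of $\partial V(\nabla y)$. It is convex and weakly compact in $L^2$. For $S\in\mathcal S$ put $\Sigma=V(\nabla y)\mathrm{Id}-\nabla y^TS$, and let $b=\kappa\nabla\Psi(y-\bar y)$.

Upper directional derivatives of $V$ are bounded by the support function of $\partial V$. By minimality and Fatou's lemma,
$$\max_{S\in\mathcal S}\int_DS:\nabla\varphi+\Sigma:\nabla\xi+b\cdot(\varphi-\nabla y\,\xi)\ \ge0 .$$
The integral is affine and weakly continuous in $S$, and linear in $(\varphi,\xi)$. By the minimax theorem, there is a single $S\in\mathcal S$ for which it is nonnegative, and hence zero, for all $(\varphi,\xi)$. Thus
$$\operatorname{div}S=b,\qquad\operatorname{div}\Sigma=-\nabla y^Tb.$$
On the flat side of $B_1^+$, we have $Se_2=0$ and $\Sigma_{12}=0$ in the weak sense.

*Step 2: the estimate for $\Sigma$.* If $D=B_1^+$, extend $\Sigma$ to $B_1$ by $P\Sigma(Px)P$, where $P=\operatorname{diag}(1,-1)$. This preserves (4.3). It creates no singular divergence on the axis, because $\xi+P\xi\circ P$ is an admissible test field for every $\xi\in C_c^\infty(B_1;\mathbb R^2)$.

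In both cases we now have $\operatorname{div}\Sigma=f$ in $B_1$, with $\|f\|_{L^2}\le C\|\nabla y\|_{L^2}$. The gradient $\Sigma_0$ of the Newtonian potential of $f$ satisfies $\operatorname{div}\Sigma_0=f$ and $\|\Sigma_0\|_{L^4(B_1)}\le C\|f\|_{L^2}$. Hence $\Sigma-\Sigma_0=\operatorname{cof}\nabla v$. Here $v\in W^{1,2}_{\rm loc}(B_1)$, by the assumption $\nabla y\in L^4$. From (4.3) and Young's inequality,
$$|\nabla v|^2\le-C\det\nabla v+C|\Sigma_0|^2.$$
For a cut-off function $\zeta$ supported in $2B\Subset B_1$, integration by parts gives
$$\Big|\int\zeta^2\det\nabla v\Big|\le C\int\zeta|\nabla\zeta|\,|v-\langle v\rangle_{2B}|\,|\nabla v|.$$
With the Sobolev–Poincaré inequality we obtain
$$\langle|\nabla v|^2\rangle_B\le C\langle|\nabla v|\rangle_{2B}^2+C\langle|\Sigma_0|^2\rangle_{2B}.$$
Apply (3.2), set $q=2p>4$, and use $|\Sigma|\le C|\nabla y|^2$ to bound $\|\nabla v\|_{L^1}$. The result is
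$$\big\||\Sigma|^{1/2}\big\|_{L^q(\frac34D)}\le C\big(\|\nabla y\|_{L^2(D)}+1\big).\tag{4.5}$$

*Step 3: the estimate for $\nabla y$.* Let $S_0(x)=\big(\int_0^{x_2}b(x_1,t)\,dt\big)\otimes e_2$. Then $|S_0|\le1$, and $S-S_0$ is divergence free in $B_1$, after extension by zero if $D=B_1^+$. So there is $w\in W^{1,2}(B_1;\mathbb R^2)$ with $\nabla w=\operatorname{cof}(S-S_0)$ in $D$. In the half-disc case we can take $w=0$ on $B_1^-$.

Choose $A'_\pm\in L_\pm$ with $A'_\pm e_1=e_1$. These matrices and their inverses are bounded by $C$. Define $h_\pm$ on $A'_\pm D$ by
$$h_+(A'_+x)=y(x)+\frac{w(x)}{\beta_-},\qquad h_-(A'_-x)=y(x)-\frac{w(x)}{\beta_+}.$$
By (4.4),
$$\operatorname{dist}\big(\nabla h_\pm(A'_\pm x),L\big)\le C\big(|\Sigma(x)|^{1/2}+1\big).$$
Moreover, $y$ is a convex combination of $h_+\circ A'_+$ and $h_-\circ A'_-$. If $D=B_1$, the claim follows from (3.3) and (4.5).

If $D=B_1^+$, then $A'_+D$ lies above the axis and $A'_-D$ lies below it. The maps $h_\pm$ have the same trace $y$ on $(-1,1)\times\{0\}$. Together they form one $W^{1,2}$ map on the domain $U$ consisting of the two half-ellipses and this segment. The set $U$ is the image of $B_1$ under a positively homogeneous $C$-bi-Lipschitz map. So (3.3) applies to $\frac12U\Subset\frac34U$ with a uniform constant, and the claim follows again. $\square$

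### 4.3 A continuity argument

**Lemma 4.3.** *For $V\in\mathcal V$ and $\sigma>0$ there is $\eta>0$ with the following property. Let $D$ be a disc or half-disc, and let $y\in W^{1,2}(D)$ satisfy*
$$\int_DV(\nabla y)\le\int_DV(\nabla y+\nabla\varphi)+\eta\int_D\big(|\nabla y|^2+|\nabla\varphi|^2\big)\quad\text{for all }\varphi\in\mathcal T(D).$$
*Then there is a $V$-minimizer $z$ in $D$ with*
$$\int_D|\nabla z|^2\le\int_D|\nabla y|^2,\qquad\int_{\frac12D}|\nabla y-\nabla z|^2\le\sigma\int_D|\nabla y|^2.$$

Here and in the rest of this section, half-discs are translates and dilates of $B_1^+$.

*Proof.* Otherwise, after scaling, there are counterexamples $y_k$ on a fixed $D$ with $\eta_k\to0$, $\|\nabla y_k\|_{L^2}=1$ and $y_k\rightharpoonup z$. By Fatou's lemma, for almost every $s<1$ a subsequence is bounded in $W^{1,2}$ on the circular boundary of $sD$. Along this subsequence, Lemma 3.2 gives
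$$\limsup_k\int_{sD}V(\nabla y_k)\le\int_{sD}V(\nabla z')\quad\text{for all }z'\in z+\mathcal T(sD).$$
By lower semicontinuity, $z$ is a $V$-minimizer in $sD$, and hence in $D$. Also, $\int_{sD}V(\nabla y_k)\to\int_{sD}V(\nabla z)$. The integrals of $V-\lambda|\cdot|^2$ and of $\lambda|\cdot|^2$ are both lower semicontinuous, so both converge. Thus $\nabla y_k\to\nabla z$ in $L^2(sD)$. For $s>\frac12$ this is a contradiction. $\square$

Call $V$ *regular* if every $V$-minimizer in $D\in\{B_1,B_1^+\}$ has $\nabla y\in L^4(\frac12D)$. By translation, scaling and covering, one then has $\nabla y\in L^4(sD)$ for all $s<1$. By Lemma 4.2, the estimate of Theorem 2.4 holds for every regular $V$, with a uniform constant.

Put $q_1=(q+4)/2$. Let $H=\mathbb R^2$ if $D=B_1$, and $H=\{x_2>0\}$ if $D=B_1^+$. A disc $B'\subset B_1$ is *admissible* if it lies in $H$ or is centered on $\partial H$.

**Lemma 4.4.** *For every regular $V$ there is $\eta>0$ with the following property. Let $D\in\{B_1,B_1^+\}$, $y\in W^{1,2}(D)$ and $M,r_0>0$. Suppose that*
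$$\int_{D'}V(\nabla y)\le\int_{D'}V(\nabla y+\nabla\varphi)+\eta\int_{D'}\big(|\nabla y|^2+|\nabla\varphi|^2+M^2\big)\tag{4.6}$$
*whenever $D'=B'\cap H$ for an admissible $B'$ of radius at most $r_0$, and $\varphi\in\mathcal T(D')$. Then $\nabla y\in L^{q_1}(sD)$ for all $s<1$.*

*Proof.* We apply Lemma 3.3, with $p=q_1$, to $f=|\nabla y|\chi_H+M'$ on an arbitrary disc of radius at most $r_0$ in $B_1$. The constant $M'$ will be large.

Let $8B$ lie in this disc. If $B$ misses $H$, take $h=M'$. Otherwise there is an admissible $B'$ with $B\subset\frac12B'$ and $B'\subset8B$. Namely, take $B'=2B$ if $2B\subset H$, and otherwise a disc of six times the radius of $B$, centered at a point of $2B\cap\partial H$.

If $\langle|\nabla y|^2\rangle_{D'}\ge M^2$, then (4.6) gives the hypothesis of Lemma 4.3 with $2\eta$. Take $h=|\nabla z|\chi_H+M'$. Since $V$ is regular, the first condition of Lemma 3.3 holds with $N=N(\lambda,\Lambda)$. The second holds if $\eta$ is small enough.

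If $\langle|\nabla y|^2\rangle_{D'}<M^2$, take $h=M'$. Both conditions hold provided $36M^2\le\sigma M'^2$. $\square$

*Proof of Theorem 2.4.* For $t\in[0,1]$ let $V_t=(1-t)\lambda|\cdot|^2+tV\in\mathcal V$. Then $|V_t-V_{t'}|\le\Lambda|t-t'|\,|\cdot|^2$. Let $T$ be the set of $t$ for which $V_t$ is regular. We have $0\in T$, by the regularity of harmonic functions and even reflection.

*$T$ is open.* Let $t_0\in T$. If $t$ is close to $t_0$, every $V_t$-minimizer satisfies (4.6) for $V_{t_0}$. So $t\in T$ by Lemma 4.4.

*$T$ is closed.* Let $t_k\in T$ converge to $t$, and let $y$ be a $V_t$-minimizer in $D$. Let $y_k$ minimize
$$z\mapsto\int_DV_{t_k}(\nabla z)+\Psi(z-y)\quad\text{in }y+\mathcal T(D).$$
Comparison with $y$ shows that $(y_k)$ is bounded in $W^{1,2}$, and that
$$\int_D\Psi(y_k-y)\le\int_D\big(V_t(\nabla y)-V_t(\nabla y_k)\big)+o(1)\le o(1).$$
Hence $y_k\rightharpoonup y$.

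A variation $\varphi\in\mathcal T(D')$ on a disc of radius $r$ changes the penalty by at most $\int_{D'}|\varphi|\le Cr\int_{D'}(|\nabla\varphi|^2+1)$. So $y_k$ satisfies (4.6) for $V_{t_k}$, with some $r_0$ depending on $k$. Lemma 4.4 gives $\nabla y_k\in L^4(sD)$ for all $s<1$. Lemma 4.2 then bounds $\nabla y_k$ in $L^q(\frac12D)$, uniformly in $k$. Therefore $\nabla y\in L^q(\frac12D)$, and $t\in T$.

Thus $V=V_1$ is regular. Estimate (2.3) follows by Hölder's inequality. $\square$

## 5 A local rigidity estimate

We need a version of geometric rigidity that tolerates short cracks. It is a local companion of the theorem of [26], and a nonlinear counterpart of the Sobolev replacement results used in linear elasticity [14, 12, 9]. Constants in this section are universal. We abbreviate $\varrho_y=\operatorname{dist}(\nabla y,SO(2))$.

**Proposition 5.1.** *There is $\theta_*>0$ with the following property. If $y\in GSBV^2(B_1)$ and $\mathcal H^1(J_y)\le\theta_*$, then there are a set $N$ with $\mathcal H^1_\infty(N)\le C\mathcal H^1(J_y)$, a map $w\in W^{1,2}(B_{1/2};\mathbb R^2)$ and $R\in SO(2)$ such that*
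$$w=y\ \text{ a.e. in }B_{1/2}\setminus N,\qquad\int_{B_{1/2}}|\nabla w-R|^2\le C\int_{B_1}\varrho_y^2.$$

We first prove an estimate in measure. As in John's work [31], we bound distances for both the map and its inverse.

**Lemma 5.2.** *There is $\theta>0$ with the following property. If $y\in GSBV^2(B_{6r}(x))$ and $\mathcal H^1(J_y)\le\theta r$, then there is a rigid motion $\mathbf a(x')=Rx'+b$, $R\in SO(2)$, with*
$$|y-\mathbf a|\le Cr\langle\varrho_y\rangle_{B_{6r}(x)}\quad\text{on most of }B_r(x).$$

*Proof.* Take $x=0$ and $r=\frac12$, and put $d=\int_{B_3}\varrho_y$. Below, $o(1)$ refers to $\theta\to0$, and $C$ does not depend on $\theta$. We prove the estimate with right-hand side $Cd/\theta$. If $d\ge\theta$, it follows from (3.1). So let $d<\theta$.

*Step 1: a Lipschitz map.* By Vitali's lemma, the points $x\in B_1$ with $\mathcal H^1(J_y\cap B_s(x))>\theta_0s$ for some $s\le2$ lie in a union $N$ of discs whose radii sum to at most $C\theta$. The set $Z$ where the maximal function of $\varrho_y\chi_{B_3}$ exceeds $1$ has measure at most $Cd$.

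For $x,x'\in B_1\setminus(N\cup Z)$ and $s\le2$, estimate (3.1) gives $|m_{x,s}-m_{x,s/2}|\le Cs$. For $s=|x-x'|$ it gives $|m_{x,s}-m_{x',s}|\le Cs$. Also, $m_{x,s}\to y(x)$ as $s\to0$ at points of approximate continuity. So $y$ agrees almost everywhere on $B_1\setminus(N\cup Z)$ with a $C$-Lipschitz map $w:\mathbb R^2\to\mathbb R^2$. It satisfies
$$\int_{B_1\setminus N}\varrho_w\le Cd,\qquad\int_{B_1}\varrho_w^2\le C\theta.$$
By geometric rigidity, after composing with a rigid motion, we may assume
$$\|w-\mathrm{id}\|_{L^\infty(B_1)}+\|\nabla w-\mathrm{Id}\|_{L^2(B_1)}=o(1).$$
In particular, $w|_{B_1}$ has degree one over $B_{3/4}$.

*Step 2: the inverse.* For almost every $z\in B_{3/4}$ define
$$g(z)=\sum_{x\in B_1,\ w(x)=z}x\operatorname{sgn}\det\nabla w(x).$$
For $\psi\in C_c^1(B_{3/4})$, the area formula and $\operatorname{div}\operatorname{cof}\nabla w=0$ give
$$\int g_i\,\partial_j\psi\,dz=\int_{B_1}x_i\,(\partial_j\psi)(w)\det\nabla w\,dx=-\int_{B_1}\psi(w)\,(\operatorname{cof}\nabla w)_{ji}\,dx.$$
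So $g\in BV(B_{3/4})$, and $Dg$ is the push-forward under $w$ of $(\operatorname{cof}\nabla w)^T\mathcal L^2|_{B_1}$. Because the degree is one, $\mathcal L^2$ is the push-forward of $(\det\nabla w)\mathcal L^2|_{B_1}$.

For unit vectors $\xi$ we have $|(\operatorname{cof}\nabla w)^T\xi|\le\det\nabla w+C\varrho_w$. Therefore
$$|Dg\,\xi|\le\mathcal L^2+C\,w_\#(\varrho_w\mathcal L^2|_{B_1}).$$
The last measure has mass at most $Cd$ outside $w(N)$, and $\mathcal H^1_\infty(w(N))\le C\theta$. Thus Lemma 3.1(ii) applies to $g$. It also applies to $w$, since $|\nabla w\,\xi|\le1+\varrho_w$.

Let $G$ consist of the points $x\in B_{1/2}$ where $w(x)=y(x)$ and $\det\nabla w(x)\ge\frac12$, and which are the only preimage of $w(x)$ in $B_1$. The multiplicity $n(z)\ge1$ of $w|_{B_1}$ satisfies
$$\int_{B_{3/4}}(n-1)\le\int_{B_1}(|\det\nabla w|-\det\nabla w)=o(1).$$
Hence $|B_{1/2}\setminus G|=o(1)$. On $G$ we have $g\circ w=\mathrm{id}$, and $w$ shrinks measures by at most a factor of two. Taking $t=1/\theta$ in Lemma 3.1, we conclude that
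$$\big||y(a)-y(b)|-|a-b|\big|\le Cd/\theta\tag{5.1}$$
for all pairs in $G\times G$ outside a set of measure $o(1)$.

*Step 3: conclusion.* By Fubini's theorem, choose $a_0,a_1,a_2\in G$ within distance $1/100$ of $0$, $e_1/4$, $e_2/4$, with two properties. First, (5.1) holds for the pairs $(a_i,a_j)$. Second, it holds for the pairs $(x,a_i)$, $i=0,1,2$, for all $x\in G$ outside a set of measure $o(1)$.

Define the matrix $A$ by $A(a_i-a_0)=y(a_i)-y(a_0)$. It is close to $\mathrm{Id}$. Polarization of (5.1) gives, for these $x$,
$$|A^TA-\mathrm{Id}|+\big|A^T(y(x)-y(a_0))-(x-a_0)\big|\le Cd/\theta .$$
So $A$ is within $Cd/\theta$ of a rotation, and the claim follows for a sufficiently small fixed $\theta$. $\square$

*Proof of Proposition 5.1.* Let $\ell=\mathcal H^1(J_y)$. Call $(z,r)$ bad if $\mathcal H^1(J_y\cap B_{6r}(z))>\theta r$. Define
$$\rho(x)=\sup\{(r-|x-z|/100)_+:(z,r)\text{ bad}\},\qquad N=\{\rho>0\},$$
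with $\rho=0$ if there are no bad pairs. The function $\rho$ is $\frac1{100}$-Lipschitz, and $\rho\le\ell/\theta$. Vitali's lemma gives $\mathcal H^1_\infty(N)\le C\ell$. Choose $\theta_*$ so small that $\rho\le\frac1{100}$ and $|B_{1/2}\setminus N|>0$.

For $0<\eta<\frac1{100}$, take a maximal family of points $x_i\in B_{1/2}$ such that the discs $B_{r_i/10}(x_i)$, with $r_i=\rho(x_i)+\eta$, are disjoint. The discs $B_{r_i/4}(x_i)$ cover $B_{1/2}$, and the discs $B_{6r_i}(x_i)\subset B_1$ have bounded overlap. Since $r_i>\rho(x_i)$, the pair $(x_i,r_i)$ is not bad. Lemma 5.2 provides rigid motions $\mathbf a_i$ with
$$|y-\mathbf a_i|\le Cr_id_i\ \text{ on most of }B_{r_i}(x_i),\qquad d_i=\langle\varrho_y\rangle_{B_{6r_i}(x_i)}.$$

Let $(\zeta_i)$ be a partition of unity on $B_{1/2}$, with $\zeta_i$ supported in $B_{r_i/2}(x_i)$ and $|\nabla\zeta_i|\le C/r_i$. If two supports meet, the discs $B_{r_i}(x_i)$ and $B_{r_j}(x_j)$ have nearly equal radii and share a third of their area. Since $\mathbf a_i-\mathbf a_j$ is affine, it follows that
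$$|\mathbf a_i-\mathbf a_j|+r_i|\nabla\mathbf a_i-\nabla\mathbf a_j|\le Cr_i(d_i+d_j)\quad\text{on }B_{r_i}(x_i).$$
Thus $w_\eta=\sum_i\zeta_i\mathbf a_i$ satisfies
$$\int_{B_{1/2}}\varrho_{w_\eta}^2\le C\sum_ir_i^2d_i^2\le C\int_{B_1}\varrho_y^2.$$

Let $x\in B_{1/2}\setminus N$ be a point of approximate continuity of $y$. The radii of the discs whose $\zeta_i$ do not vanish at $x$ are at most $2\eta$, and $r_id_i\le C\|\varrho_y\|_{L^2(B_{6r_i}(x_i))}\to0$ as $\eta\to0$. Hence $w_\eta(x)\to y(x)$. Apply geometric rigidity to $w_\eta$, and let $w$ be a weak limit in $W^{1,2}$ along a sequence $\eta\to0$. $\square$

## 6 Density bounds and existence of strong solutions

For a minimizer $y$ of $E_\varepsilon$ and $B_r(x)\subset\Omega$, define
$$a(x,r)=\frac{E_\varepsilon(y,B_r(x))}r,\qquad e(x,r)=\frac{\varepsilon\,a(x,r)}r.$$
The second quantity plays the role of the mean squared strain. The map $y(x+r\,\cdot)/r$ is a minimizer of $E_{\varepsilon/r}$, and this rescaling preserves $a$ and $e$. Replacing $y$ in a slightly smaller disc by an affine map of zero elastic energy shows that
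$$a(x,r)\le2\pi.\tag{6.1}$$

### 6.1 A decay lemma

**Lemma 6.1.** *Assume (W1) and (W2). There are $\tau,\theta_1\in(0,\frac18)$ and $M\ge1$, depending only on $W$, such that*
$$a(x,\tau r)\le\tfrac12a(x,r)$$
*whenever $\mathcal H^1(J_y\cap B_r(x))\le\theta_1r$ and $e(x,r)\ge M$. If (W3) holds, the last condition may be replaced by $e(x,r)\le1/M$.*

*Proof.* Fix $\tau$, to be chosen in terms of $\lambda,\Lambda$, and suppose the lemma fails. After scaling, we find minimizers $y_k$ of $E_{\varepsilon_k}$ in $B_1$ with $\sum_k\mathcal H^1(J_{y_k})<\infty$ and the following properties. The numbers $e_k=\varepsilon_kE_{\varepsilon_k}(y_k,B_1)>0$ tend to $\infty$, or they tend to $0$ and (W3) holds. Moreover,
$$\frac{\varepsilon_k}{e_k}E_{\varepsilon_k}(y_k,B_\tau)>\frac\tau2.\tag{6.2}$$

In both cases, $\limsup_ke_k^{-1}\int_{B_1}\varrho_{y_k}^2\le C(\lambda)$. Take $w_k,R_k,N_k$ from Proposition 5.1, and set
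$$u_k=e_k^{-1/2}(R_k^Tw_k-\mathrm{id}-b_k),$$
with $b_k$ chosen so that $u_k$ has mean zero. Along a subsequence, $u_k\rightharpoonup u$ in $W^{1,2}(B_{1/2})$, and $\int_{B_{1/2}}|\nabla u|^2\le C(\lambda)$.

The integrands $W_k(G)=e_k^{-1}W(\mathrm{Id}+\sqrt{e_k}\,G)$ satisfy $0\le W_k(G)\le C(1+|G|^2)$. They converge locally uniformly to $W_\infty=V$ if $e_k\to\infty$, and to $W_\infty=Q$ if $e_k\to0$.

*Lower bound.* Let $\tilde u_k$ be the equi-integrable modification from Section 3.2. Since $|N_k|\to0$, we obtain for $s<\frac12$
$$\frac{\varepsilon_k}{e_k}E_{\varepsilon_k}(y_k,B_s)\ge\int_{B_s\setminus N_k}W_k(\nabla u_k)\ge\int_{B_s}W_\infty(\nabla\tilde u_k)-o(1)\ge\int_{B_s}W_\infty(\nabla u)-o(1).$$

*Upper bound.* We have $\sum_k\mathcal H^1_\infty(N_k)<\infty$. So for almost every $s<\frac12$, the circle $\partial B_s$ misses $N_k$ for large $k$, and $y_k$ and $w_k$ have the same trace on it. By Fatou's lemma, we may also assume that a subsequence of $(u_k)$ is bounded in $W^{1,2}(\partial B_s)$.

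Given $z\in u+W_0^{1,2}(B_s)$, Lemma 3.2 provides $z_k\to z$ in $W^{1,2}(B_s)$ with $z_k=u_k$ on $\partial B_s$. Replace $y_k$ in $B_s$ by $R_k(\mathrm{id}+b_k+\sqrt{e_k}z_k)$. This competitor has no jump in $\overline{B_s}$, up to a null set. Along the subsequence, minimality gives
$$\limsup_k\frac{\varepsilon_k}{e_k}E_{\varepsilon_k}(y_k,B_s)\le\int_{B_s}W_\infty(\nabla z).$$

*Conclusion.* The two bounds show that $u$ minimizes $\int W_\infty$ in $B_{1/2}$ for its own boundary values. Taking $z=u$ and $s\in(\tau,2\tau)$, we infer from (6.2) that
$$\frac\tau2\le\int_{B_{2\tau}}W_\infty(\nabla u)\le C(\lambda,\Lambda)\,\tau^{1+\delta}.$$
For $W_\infty=V$, the last inequality is (2.3). For $W_\infty=Q$, we have $\lambda|\operatorname{sym}G|^2\le Q(G)\le\Lambda|G|^2$, and it follows from interior estimates for elliptic systems with constant coefficients. For small $\tau$ this is a contradiction. $\square$

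### 6.2 Proof of the density bounds

By scaling we may take $\varepsilon=1$, so that $e(x,r)=a(x,r)/r$.

*Proof of Theorem 2.1 (i) and (ii).* Let $r_*=\tau\theta_1/M$. If $r\le r_*$ and $a(x,r)\le\theta_1$, then
$$a(x,\tau r)\le\max\{\tfrac12a(x,r),\,Mr/\tau\}\le\theta_1.$$
Indeed, either Lemma 6.1 applies or $a(x,r)\le Mr$. By iteration, $a(x,s)\to0$ as $s\to0$.

If $a(x,r)\le\theta_1/2$, this argument applies to $(x',r/2)$ for every $x'\in B_{r/2}(x)$. The rectifiable set $J_y$ has density one at almost all of its points, so $\mathcal H^1(J_y\cap B_{r/2}(x))=0$. Consequently,
$$a(x,r)>\theta_1/2\quad\text{and}\quad e(x,r)\ge M\qquad\text{for }x\in K,\ r\le r_*.$$

Choose $n$ with $2^{-n}\,2\pi\le\theta_1/2$. Suppose that $\mathcal H^1(J_y\cap B_r(x))\le\theta_1\tau^nr$ for such $x$ and $r$. Then Lemma 6.1 could be applied $n$ times, and (6.1) would give $a(x,\tau^nr)\le\theta_1/2$, which is false. So $\mathcal H^1(J_y\cap B_r(x))\ge cr$ for $r\le r_*$. By monotonicity, the same holds for $r\le1$ with a smaller $c$.

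The density of $\mathcal H^1|_{J_y}$ vanishes at $\mathcal H^1$-almost every point outside $J_y$ [5, Section 2.9]. Hence $\mathcal H^1(K\setminus J_y)=0$. Together with (6.1), this proves (ii).

In $\Omega\setminus K$, the map $y$ belongs to $W^{1,2}_{\rm loc}$ and locally minimizes $\int W$. By (2.1), it satisfies (4.6) for any prescribed $\eta$ and a suitable $M$. Since $V$ is regular, Lemma 4.4 gives $y\in W^{1,q_1}_{\rm loc}(\Omega\setminus K)$. $\square$

*Proof of Corollary 2.2.* For quasiconvex $W$, the energy $E_\varepsilon$ is lower semicontinuous with respect to convergence in measure [4, 15]. By Friedrich's existence theorem [24], $E_\varepsilon(\cdot,\Omega')$ has a minimizer $y$ among the maps in $GSBV^2(\Omega')$ that equal $g$ outside $\overline\Omega$.

Every pair of finite energy in the strong problem defines such a map, with jump set in $\Omega$ contained in $K$ up to a null set. To see this, apply [5, Proposition 4.4] to truncations. So the strong infimum is not smaller than the weak one, once the fixed energy of $g$ outside $\Omega$ is subtracted. By Theorem 2.1(i), the weak minimizer and its crack attain this value. $\square$

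*Proof of Theorem 2.3.* Let $x\in K$. By (ii) and monotonicity, for every $r_1\ge1$ we have
$$\mathcal H^1(K\cap B_r(x))\ge cr/r_1\qquad\text{for }r\le r_1.\tag{6.3}$$
Fix $0<\theta_2<\min\{\theta_1,c/(2\pi M)\}$, and suppose that $a(x,r)\le\theta_2$. Then $r>2\pi M$ by (6.3), so $e(x,r)\le1/M$. Lemma 6.1 gives $a(x,\tau r)\le\theta_2$. Iterating, we reach a radius below $2\pi M$, a contradiction. Hence $a(x,r)>\theta_2$ for all admissible radii.

Choose $n$ with $2^{-n}\,2\pi\le\theta_2$. If $r\ge2\pi M\tau^{-n}$ and $\mathcal H^1(K\cap B_r(x))\le\theta_1\tau^nr$, then $n$ applications of Lemma 6.1 give $a(x,\tau^nr)\le\theta_2$, which is false. The smaller radii are covered by (6.3). This proves (2.2) on all scales.

For the sequence $y_k$, the upper bound in (2.2) gives a weak\* limit $\mu$ along a subsequence. Every point of $\operatorname{spt}\mu$ is a limit of points of $K_k$. Conversely, let points of $K_k$ accumulate at $x\in\Omega$. The lower bound gives $\mu(B_r(x))\ge cr$, so $x\in\operatorname{spt}\mu$. These two statements are the asserted convergence of sets. The upper bound for $\mu$ follows from (6.1). $\square$

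## 7 Proof of the partial regularity result

Let $\varepsilon=1$ and let $y$ be a minimizer. By Theorem 2.1(i), $y$ is continuous in $\Omega\setminus K$. For $x\in K$ and $B_r(x)\subset\Omega$, put
$$\omega(x,r)=\frac1r\int_{B_r(x)}|\nabla y|^2+\sqrt r.$$
For $0<\gamma<\frac1{200}$, call $(x,r)$ *$\gamma$-flat* if there is a unit vector $\nu$ such that:

* **(F1)** $|(x'-x)\cdot\nu|\le\gamma r$ for all $x'\in K\cap B_r(x)$;
* **(F2)** $\mathcal H^1(K\cap B_r(x))\le(2+\gamma)r$;
* **(F3)** $\omega(x,r)\le\gamma^5$;
* **(F4)** the means $m^\pm$ of $y$ over $B_{r/4}(x\pm r\nu/2)$ satisfy $|m^+-m^-|^2\ge r/\gamma$.

The use of a normalized jump as in (F4), and of level sets to fill holes in the crack, is taken from David's theory [16]. A related compactness argument for the energy decay appears in [6].

**Lemma 7.1.** *There are $\tau\in(0,\frac1{16})$, depending only on $\lambda,\Lambda$, and $\gamma_0,C>0$, depending only on $W$, with the following property. If $\gamma\le\gamma_0$ and $(x,r)$ is $\gamma$-flat, then $(x,\tau r)$ is $\gamma$-flat and $\omega(x,\tau r)\le\frac12\omega(x,r)$. Moreover, there is a line $\Pi$ through $x$ with*
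$$\sup_{K\cap B_{r/3}(x)}\operatorname{dist}(\cdot,\Pi)+\sup_{\Pi\cap B_{r/3}(x)}\operatorname{dist}(\cdot,K)\le C\omega(x,r)^{1/4}r.\tag{7.1}$$

*Proof.* Write $\omega=\omega(x,r)$. We use coordinates with $x=0$ and $\nu=e_2$. This replaces $W$ by its composition with a rotation on the right, which does not affect any of the constants.

Pass to $u=r^{-1/2}y(r\,\cdot)$ on $B_1$, and keep the notation $K$, $m^\pm$ for the rescaled objects. Then $u$ minimizes $\int W_r(\nabla u)+\mathcal H^1(J_u)$, where $W_r(G)=rW(G/\sqrt r)$. We have
$$\int_{B_1}|\nabla u|^2\le\omega,\qquad r\le\omega^2,\qquad j:=|m^+-m^-|\ge\gamma^{-1/2}.$$
By (2.1),
$$|W_r(G)-V(G)|\le\eta|G|^2+C_\eta\omega^2.\tag{7.2}$$
By (F1) and Poincaré's inequality,
$$\int_{B_1\cap\{\pm x_2>\gamma\}}|u-m^\pm|^2\le C\omega.\tag{7.3}$$

*Step 1: a good circle.* There is a set of radii $s\in(\frac1{100},1)$, of measure at least $0.98$, with the following properties:

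* $K\cap\partial B_s$ is finite, and $u$ is of class $W^{1,2}$ on each component of $\partial B_s\setminus K$;
* $\int_{\partial B_s}|\nabla u|^2\le C\omega$;
* $|u-m^\pm|\le C\sqrt\omega$ on $\partial B_s\cap\{\pm x_2>\gamma\}$.

Since $j\gg\sqrt\omega$, each of the two arcs of $\partial B_s\cap\{|x_2|\le\gamma\}$ meets $K$ for these radii. On the other hand, (F2) gives $\int_0^1\#(K\cap\partial B_s)\,ds\le2+\gamma$. So we can choose such an $s\in(\frac12,\frac34)$ for which $K\cap\partial B_s$ consists of exactly two points $a,b$. On the upper and lower arcs $\Gamma^\pm$ between them, $|u-m^\pm|\le C\sqrt\omega$.

The chord $[a,b]$ is within $C\gamma$ of the horizontal diameter. There is a diffeomorphism $\Phi:\overline{B_1}\to\overline{B_s}$ that maps the horizontal diameter onto the chord and satisfies $|\nabla\Phi-s\,\mathrm{Id}|+|\Phi(0)|\le C\gamma$. For instance, compose
$$z\mapsto\frac{(\sqrt{1-h^2}\,z_1,\ z_2+h)}{1+hz_2},\qquad h=O(\gamma),$$
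with a rotation and a dilation.

*Step 2: comparison with the chord.* Let $z^\pm\in W^{1,2}(B_1^\pm)$ equal $u\circ\Phi$ on the two half-circles. Then $z^\pm\circ\Phi^{-1}$ defines a competitor whose crack in $\overline{B_s}$ lies in the chord. Hence
$$\int_{B_s}W_r(\nabla u)+\mathcal H^1(K\cap B_s)\le|a-b|+\sum_\pm\int_{\Phi(B_1^\pm)}W_r\big(\nabla(z^\pm\circ\Phi^{-1})\big).\tag{7.4}$$
Harmonic extensions, as in Lemma 3.2, give
$$\mathcal H^1(K\cap B_s)\le|a-b|+C\omega.\tag{7.5}$$

For the reverse bound, consider the segments in $B_s$ that cross the chord orthogonally. Each joins $\Gamma^-$ to $\Gamma^+$. On almost every such segment that misses $K$, the map $u$ varies by at least $j/2$, so the integral of $|\nabla u|^2$ over it is at least $j^2/8$. These segments therefore have measure at most $8\omega/j^2$, and
$$\mathcal H^1(K\cap B_s)\ge|a-b|-8\gamma\omega.\tag{7.6}$$

*Step 3: decay of the energy.* We claim that, for a suitable $\tau$ and all small $\gamma$,
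$$\int_{B_\tau}|\nabla u|^2\le\tau\omega/4.\tag{7.7}$$
This implies $\omega(x,\tau r)\le\omega/4+\sqrt\tau\,\omega\le\omega/2$.

Suppose that (7.7) fails along a sequence with $\gamma_k\to0$. After passing to a subsequence, we may assume that the rotations of the coordinates converge; we write $V$ for the limiting integrand, which lies in $\mathcal V$. Put
$$v_k^\pm=\omega_k^{-1/2}(u_k\circ\Phi_k-m_k^\pm),$$
and let $G_k$ be their common approximate gradient. By (7.3), along a subsequence $v_k^\pm\rightharpoonup v^\pm$ in $W^{1,2}(B_1\cap\{\pm x_2>\eta\})$ for every $\eta>0$. Here $v^\pm\in W^{1,2}(B_1^\pm)$ and $\int_{B_1^\pm}|\nabla v^\pm|^2\le1$. By Step 1, the traces also converge weakly in $W^{1,2}$ on the half-circles.

Let $z^\pm\in v^\pm+\mathcal T(B_1^\pm)$. By Lemma 3.2, choose $z_k^\pm\to z^\pm$ with the traces of $v_k^\pm$, and insert $m_k^\pm+\sqrt{\omega_k}z_k^\pm$ in (7.4). Use (7.6) and (7.2), and divide by $\omega_k$. Since $\int V$ is invariant under dilations of the domain, we obtain
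$$\limsup_k\int_{B_1}V(G_k)\le\sum_\pm\int_{B_1^\pm}V(\nabla z^\pm).$$
On every open $U\subset B_1$, lower semicontinuity gives
$$\liminf_k\int_UV(G_k)\ge\sum_\pm\int_{U\cap B_1^\pm}V(\nabla v^\pm).$$
Thus $v^\pm$ are $V$-minimizers in the half-discs, and the total energies converge. Taking $U=B_1\setminus\overline{B_{3\tau}}$ and using (2.3), we get
$$\limsup_k\int_{B_{3\tau}}V(G_k)\le\sum_\pm\int_{3\tau B_1^\pm}V(\nabla v^\pm)\le C(\lambda,\Lambda)\,\tau^{1+\delta}.$$
For $B_1^-$, we apply (2.3) after the change of variables $x\mapsto-x$, which leaves $V$ unchanged by frame indifference. Since $\Phi_k^{-1}(B_\tau)\subset B_{3\tau}$ for large $k$, this contradicts the failure of (7.7) if $\tau$ is small.

*Step 4: flatness.* Let $f=(u-m^-)\cdot(m^+-m^-)/j$. Then $f<j/4$ on $\Gamma^-$ and $f>3j/4$ on $\Gamma^+$. By the coarea formula, there is $t\in(j/4,3j/4)$ such that $E=B_s\cap\{f>t\}$ has finite perimeter and
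$$\mathcal H^1\big((\partial^*E\cap B_s)\setminus K\big)\le\frac2j\int_{B_1}|\nabla u|\le C\sqrt\omega.$$
The oriented boundary of $E$ consists of $\Gamma^+$ and an integral 1-current carried by $\partial^*E\cap B_s$, with endpoints $a,b$. Such a current decomposes, with additive mass, into a simple arc and loops [20, 4.2.25]. So there is a simple Lipschitz arc $\Upsilon\subset\overline{B_s}$ from $a$ to $b$ with $\mathcal H^1(\Upsilon\setminus K)\le C\sqrt\omega$. Combining $\mathcal H^1(\Upsilon)\ge|a-b|$ with (7.5), we find
$$\mathcal H^1(\Upsilon)\le|a-b|+C\sqrt\omega,\qquad\mathcal H^1\big((K\cap B_s)\setminus\Upsilon\big)\le C\sqrt\omega.\tag{7.8}$$

By the first inequality, $\Upsilon$ is within Hausdorff distance $C\omega^{1/4}$ of the chord. By the second inequality and (2.2), every point of $K\cap B_{1/3}$ is within $C\sqrt\omega$ of $\Upsilon$. Since $a\in K$ and $\mathcal H^1(\Upsilon\setminus K)\le C\sqrt\omega$, every point of $\Upsilon$ is within $C\sqrt\omega$ of $K$. As $0\in K$, the line $\Pi$ through $0$ parallel to the chord satisfies (7.1).

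The projection of $\Upsilon\setminus B_\tau$ covers the chord, except for an interval of length $2\tau$. So (7.8) also gives
$$\mathcal H^1(K\cap B_\tau)\le2\tau+C\sqrt\omega.$$
Since $\omega^{1/4}\le\gamma^{5/4}$, conditions (F1) and (F2) hold at the radius $\tau r$ for small $\gamma$, with $\nu$ normal to $\Pi$. Condition (F3) follows from Step 3.

Finally, the two new discs in (F4) lie in $\{\pm x_2>\gamma\}$. By (7.3), the new means differ from $m^\pm$ by at most $C\sqrt\omega/\tau$. Their squared distance is therefore at least $j^2/4\ge\tau/\gamma$, which is (F4) at the radius $\tau r$. $\square$

*Proof of Theorem 2.1(iii).* Put $\gamma_1=\gamma_0/10$, and suppose that $(x,r)$ is $\gamma_1$-flat. Then $(x',(1-\gamma_1)r)$ is $\gamma_0$-flat for every $x'\in K\cap B_{\gamma_1r}(x)$, with the same $\nu$. This is immediate for (F1)–(F3), and (F4) follows from (7.3).

Iterate Lemma 7.1 at each of these points, and let $\alpha=\frac14\log2/\log(1/\tau)$. For every $\rho\le r/4$, there is a line through $x'$ whose two-sided distance from $K$ in $B_\rho(x')$, in the sense of (7.1), is at most $C(\rho/r)^\alpha\rho$. A closed set with this property, at all of its points near $x$ and all small radii, is a $C^{1,\alpha}$ curve near $x$ [17, Proposition 9.1].

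It remains to show that $\mathcal H^1$-almost every $x\in K$ has a $\gamma_1$-flat radius. At almost every $x\in K$, the following hold [5]:

* $K$ has density one and an approximate tangent line;
* $r^{-1}\int_{B_r(x)}|\nabla y|^2\to0$ as $r\to0$;
* $y$ has distinct one-sided approximate limits $y^\pm(x)$ with respect to that line.

These facts give (F2) and (F3) for small $r$. By the lower bound in (2.2), the approximate tangent is a true tangent, which gives (F1). By Poincaré's inequality, $m^\pm\to y^\pm(x)$ as $r\to0$, which gives (F4).

The points near which $K$ is a $C^{1,\alpha}$ curve thus form a relatively open subset of $K$ of full measure. $\square$
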